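\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\Hh}{\mathcal H}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Regularity and critical dimension for minimizers of the $\ell^p$ perimeter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study sets $E\subset \R^n$ which minimize the anisotropic perimeter
$$\int_{\p^*E}\left(|\nu_1|^p+\dots+|\nu_n|^p\right)^{1/p}\,d\Hh^{n-1},$$
an energy which is not elliptic unless $p=2$. For $p\ge 2$, and for $p$ slightly below $2$, we prove that $\p E$ is of class $C^{1,\alpha}$ outside a closed set of zero $\Hh^{n-3}$ measure.

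The first dimension in which singularities occur is $8$ if $p$ is close to $2$, and it is $4$ if $p\ge 9$. For $p$ close to $2$ we also obtain the Bernstein theorem for graphs over $\R^m$, $m\le 7$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with sets $E\subset\R^n$ which minimize a surface energy of the form
$$P_\Phi(E,\Omega)=\int_{\p^*E\cap\Omega}\Phi(\nu_E)\,d\Hh^{n-1},$$
where $\Phi$ is a norm and $\nu_E$ is the outer normal. We ask how regular $\p E$ is, and in which dimension singular points first appear.

For the Euclidean norm the answer is classical. Minimizers are smooth if $n\le 7$, and the Simons cone is a singular minimizer in $\R^8$, see \cite{BDG} and the book of Giusti \cite{G}.

A second well understood class is that of the elliptic integrands, the smooth norms whose unit sphere has positive curvature. Almgren \cite{A} proved regularity almost everywhere, and Schoen, Simon and Almgren \cite{SSA} showed that the singular set has zero $\Hh^{n-3}$ measure. Figalli \cite{F} extended the theory to elliptic integrands of class $C^{1,1}$. Morgan \cite{Mo} found an elliptic integrand with a singular minimizing cone in $\R^4$, see also \cite{MY}. If $\Phi$ is close to the Euclidean norm in $C^3$, then there are no singularities for $n\le7$ \cite{SSA}, and entire minimal graphs over $\R^m$ are flat for $m\le 7$ \cite{Si}. Recently Chen and Lan \cite{CL} obtained the Bernstein theorem assuming closeness in $C^2$.

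Much less is known without ellipticity, and we refer to \cite{ANP} for some results about general norms. The basic examples of strictly convex norms which are not elliptic are
$$|\nu|_p:=\left(|\nu_1|^p+\dots+|\nu_n|^p\right)^{1/p},\quad\quad 1<p<\infty,\quad p\neq2.$$
Along each coordinate hyperplane one curvature of the unit sphere vanishes if $p>2$, and is infinite if $p<2$. The results for elliptic integrands therefore do not apply, however close $p$ is to $2$. To our knowledge, for $n\geq 3$ it was open even whether minimizers are $C^1$ near almost every boundary point.

The same degeneracy is present in the orthotropic equation
\begin{equation}\label{ort}
\sum_i\p_i\left(|\p_iv|^{p_i-2}\p_iv\right)=0.
\end{equation}
In the plane and for equal exponents, its solutions are $C^1$ by a theorem of Bousquet and Brasco \cite{BB1}. When $p_i\ge 2$, bounded solutions in any dimension are Lipschitz \cite{BB2}, and in a recent preprint Lee, Ok and Stroffolini \cite{LOS} proved that they are $C^{1,\alpha}$.

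We write $P_p$ for the perimeter associated with $|\cdot|_p$. Our first theorem is the counterpart for $P_p$ of the regularity results in \cite{SSA}.

\begin{thm}\label{T1}
There exists $\eta=\eta(n)>0$ with the following property. Let $p>2-\eta$, and let $E$ be a minimizer of $P_p$ in an open set $\Omega\subset\R^n$. Then $\p E\cap\Omega$ is a hypersurface of class $C^{1,\alpha}$, $\alpha=\alpha(n,p)>0$, outside a relatively closed set $\Sigma$ with $\Hh^{n-3}(\Sigma)=0$. The set $\Sigma$ is empty if
$$\mbox{either $n\le 3$, \quad or $n\le 7$ and $|p-2|<\eta$.}$$
\end{thm}

Both restrictions on $n$ are sharp. Let $k(p)$ denote the smallest dimension in which a minimizer of $P_p$ can have a singular point.

\begin{thm}\label{T2}
We have $k(p)=8$ for all $p$ sufficiently close to $2$, and $k(p)=4$ for all $p\ge 9$.
\end{thm}

We do not determine $k(p)$ for the intermediate exponents, and we leave open the regularity of minimizers when $p$ is well below $2$.

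The main step is to show that flat minimizers are regular, with estimates that are locally uniform in $p$. There are two difficulties. A flat minimizer is not known to be a graph, and the usual tilt-excess estimates require ellipticity. In addition, there is no single linearized problem, since each component of the normal can be large, small or comparable with respect to the relevant power of the flatness. We measure flatness in boxes whose sides depend on these components. After rescaling, flat minimizers converge to graphs of solutions of \eqref{ort} with exponents $p_i\in\{2,p\}$. If $p\to2$ the limit is harmonic, so our results for $p$ near $2$ do not depend on \cite{LOS}. For larger $p$ we use \cite{LOS} to know that the limit is differentiable.

Several tools are borrowed from earlier work. Improving flatness by compactness goes back to De Giorgi, and we measure it by the height as in \cite{S}. Intrinsic scaling is common for degenerate equations, and it is used for \eqref{ort} in \cite{LOS}. Flatness estimates which are uniform in a parameter were used to inherit the dimension $7$ from minimal surfaces in \cite{SSA}, and for other problems in \cite{CV,DS}. To bound $\Sigma$ we compare $E$ with its translates as in \cite{SV,CSV}. Our examples are based on the sub-calibration method of De Philippis and Paolini \cite{DP}.

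In Section 2 we fix the notation and state the remaining results. Section 3 contains the convergence of flat minimizers to solutions of the limiting equation, and in Section 4 we deduce the improvement of flatness. In Section 5 we classify global minimizers, estimate the singular set and construct the singular cones.

\section{Main results}

For a set $E$ of locally finite perimeter and a bounded open set $U$, we define the deficit
$$\Def(E,U):=\sup\left\{P_p(E,U)-P_p(E',U)\ :\ E\triangle E'\Subset U\right\}.$$
It is superadditive over disjoint open sets. We call $E$ a minimizer in $\Omega$ if $\Def(E,U)=0$ for all $U\Subset\Omega$, and a global minimizer if $\Omega=\R^n$. A minimizer is identified with the set of its points of density one. We denote by $\Sigma$ the set of points of $\p E$ near which $\p E$ is not a $C^1$ hypersurface.

We use the following standard facts. Their proofs for the Euclidean norm (see \cite{G,Ma}) apply to any norm, with constants which here are uniform in $p$.

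\smallskip

1) If $E$ is a minimizer in $B_{2r}(x)$ and $x\in\p E$, then both $E$ and its complement have measure at least $cr^n$ in $B_r(x)$, and $\Hh^{n-1}(\p^*E\cap B_r(x))\le Cr^{n-1}$.

2) Let $p_k\to p$, and assume that the deficits of $E_k$ with respect to $P_{p_k}$ tend to $0$ in each $U\Subset\Omega$. Then a subsequence converges in $L^1_{loc}(\Omega)$ to a minimizer of $P_p$. If the $E_k$ are minimizers, their boundaries converge locally in the Hausdorff sense.

\smallskip

In low dimensions we can classify the global minimizers.

\begin{thm}\label{TG}
There exists $\eta>0$ such that the following statements hold.

a) Assume that $n\le7$ and $|p-2|<\eta$, or that $n\le3$ and $p\ge2$. Then every global minimizer of $P_p$ with nonempty boundary is a half-space.

b) Assume that $m\le 7$ and $|p-2|<\eta$. Then every locally Lipschitz weak solution of
$$\sum_{i=1}^m\p_i\left(\frac{|\p_iu|^{p-2}\p_iu}{(1+|\nabla u|_p^p)^{1-1/p}}\right)=0\quad\mbox{in}\quad\R^m$$
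is affine.
\end{thm}

The singular examples are explicit. Here and below $q=p/(p-1)$ is the dual exponent.

\begin{prop}\label{PC}
Let $m\ge2$ and
\begin{equation}\label{thr}
p\ge 1+\frac{8(m-1)}{(2m-3)^2}.
\end{equation}
Then the cone $\{(y,z)\in\R^m\times\R^m:|y|_q<|z|_q\}$ is a global minimizer of $P_p$.
\end{prop}

Condition \eqref{thr} reads $p\ge9$ in $\R^4$, $p\ge 25/9$ in $\R^6$, and $p\ge 49/25$ in $\R^8$. For $p>2$ these cones are no better than $C^{1,1/(p-1)}$ at the regular points where a coordinate vanishes. Thus $C^{1,\alpha}$ cannot be replaced by $C^{1,1}$ in Theorem \ref{T1}.

We say that $E$ is $\delta$-flat in $B_r(x_0)$ if, for some unit vector $e$,
$$\{(x-x_0)\cdot e<-\delta r\}\subset E\subset\{(x-x_0)\cdot e\le\delta r\}\quad\mbox{in}\quad B_r(x_0).$$
The notion that we iterate is a different one. Given $\nu$ with $|\nu|_p=1$ and $\eps\in(0,1)$, let
$$\omega_i=\omega_i(\nu,\eps):=\left(|\nu_i|+\eps^{2/p}\right)^{\frac{p-2}2},\quad\quad Q_r(\nu,\eps):=\{|x_i|<r\,\omega_i,\ \ 1\le i\le n\}.$$

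\begin{defn}
We write $E\in\mathcal S(r,\eps)$ if $0\in\p E$ and there exists $\nu$, $|\nu|_p=1$, such that $E$ is a minimizer of $P_p$ in $Q_r(\nu,\eps)$ and
$$\{x\cdot\nu<-\eps r\}\subset E\subset\{x\cdot\nu\le\eps r\}\quad\mbox{in}\quad Q_r(\nu,\eps).$$
\end{defn}

In this box the natural size of a change of slope in the direction $e_i$ is $\eps/\omega_i$. The sides are chosen so that such a change costs an energy of order $\eps^2$ per unit area, for every $i$.

\begin{thm}\label{TI}
Let $p_0\ge2$. There exist $\eta,\eps_0,\rho_0>0$, depending only on $n$ and $p_0$, such that if $|p-p_0|<\eta$ and $\eps\le\eps_0$, then every $E\in\mathcal S(1,\eps)$ satisfies
$$E\in\mathcal S\left(\rho,\eps/2\right)\quad\mbox{for some}\quad\rho\in[\rho_0,1/2].$$
\end{thm}

\begin{cor}\label{CF}
Let $p$ be as in Theorem $\ref{TI}$. There exist $\delta_0,\alpha,C>0$, depending only on $n$ and $p_0$, such that if a minimizer in $B_1$ is $\delta_0$-flat in $B_1$, then it is $Cr^\alpha$-flat in $B_r(x)$ for all $x\in\p E\cap B_{1/2}$ and $r\le1/2$. In particular $\p E\cap B_{1/2}$ is a $C^{1,\alpha}$ hypersurface.
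\end{cor}

When $p_0>2$, the proof uses the next result from \cite{LOS}, which incorporates the Lipschitz estimate of \cite{BB2}.

\begin{thm}[\cite{LOS}]\label{TL}
Let $2\le p_i<\infty$, and let $v$ be a locally bounded weak solution of \eqref{ort} in an open set, with $\p_iv\in L^{p_i}_{loc}$. Then $\nabla v$ is locally H\"older continuous.
\end{thm}

\section{Convergence to the limiting equation}

In this section we consider sequences
$$p_k\to p_0\ge2,\quad\quad\eps_k\to0,\quad\quad E_k\in\mathcal S(1,\eps_k),$$
where $E_k$ minimizes $P_{p_k}$. We write $p$, $\eps$, $\nu$, $\omega_i$ for the quantities associated with $E_k$. Constants are independent of $k$, and all statements are meant for $k$ large.

After passing to a subsequence and permuting the coordinates, we may assume that
$$\nu\to\bar\nu,\quad\bar\nu_n\ne0,\quad\quad\eps^{-2/p}\nu_i\to c_i\in[-\infty,\infty].$$
The degenerate directions are those in $I:=\{i:|c_i|<\infty\}$. Clearly $n\notin I$.

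Let $\nu^*$ be the vector with components $\nu_i^*=\mathrm{sgn}(\nu_i)|\nu_i|^{p-1}$, so that $\nu\cdot\nu^*=|\nu^*|_q=1$. Both $|\nu_i|\omega_i$ and $|\nu_i^*|/\omega_i$ are at most $(|\nu_i|+\eps^{2/p})^{p/2}$. Hence, whether or not $\bar\nu_i=0$,
\begin{equation}\label{d}
\nu_i\,\omega_i\to d_i,\quad\quad\nu_i^*/\omega_i\to d_i,\quad\quad d_i:=\mathrm{sgn}(\bar\nu_i)|\bar\nu_i|^{p_0/2}.
\end{equation}
We have $|d|=1$, $d_n\ne0$, and $d_i=0$ for $i\in I$.

We introduce the linear coordinates $(y,t)\in\R^{n-1}\times\R$ given by
$$t=\frac{x\cdot\nu}\eps,\quad\quad y_i=\frac{x_i-(x\cdot\nu)\nu_i^*}{\omega_i},\quad i<n.$$
Equivalently $x=\bar x+\eps t\nu^*$, with $\bar x\cdot\nu=0$ and $\bar x_i=\omega_iy_i$ for $i<n$. By \eqref{d},
\begin{equation}\label{yb}
|y|\le Cr\quad\mbox{in}\quad Q_r(\nu,\eps),
\end{equation}
and there is a fixed ball $D\subset\R^{n-1}$, centered at $0$, such that the cylinder $D\times(-4,4)$ lies in the image of $Q_1(\nu,\eps)$. We work in this cylinder. Let $\tilde E_k$ be the image of $E_k$, let $\Gamma_k$ be its reduced boundary, and let $N=(N',N_n)$ be its outer normal. Then
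$$\{t<-1\}\subset\tilde E_k\subset\{t\le1\}.$$

For $\xi\in\R^{n-1}$ we set
$$T\xi:=\zeta-(\zeta\cdot\nu^*)\nu,\quad\mbox{where}\quad\zeta=\left(\frac{\eps\xi_1}{\omega_1},\dots,\frac{\eps\xi_{n-1}}{\omega_{n-1}},0\right).$$
Then
\begin{equation}\label{T}
x\cdot T\xi=\eps\,y\cdot\xi,\quad\quad\nu^*\cdot T\xi=0.
\end{equation}
By the first identity, $\tilde E_k$ minimizes the perimeter associated with the norm
$$\Phi_k(N):=|TN'+N_n\nu|_p.$$
By the second one, $\Phi_k(N)\ge|N_n|$. We define
$$H_k(N):=\frac{\Phi_k(N)-|N_n|}{\eps^2},\quad\quad F_k(\xi):=H_k(-\xi,1).$$
The function $F_k$ is nonnegative, convex and $C^1$. Since $\Phi_k$ is even,
\begin{equation}\label{HF}
H_k(N)=|N_n|\,F_k(-N'/N_n)\quad\mbox{if}\quad N_n\ne0.
\end{equation}
Finally, let
$$\beta_p(a,s):=|a+s|^p-|a|^p-p\,\mathrm{sgn}(a)|a|^{p-1}s.$$

\begin{lem}\label{LG}
We have $F_k(2\xi)\le CF_k(\xi)$ for all $\xi$, and $F_k$ converges locally uniformly to
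$$G(\xi):=\frac1{p_0}\sum_{i\in I}\beta_{p_0}(c_i,-\lambda_i\xi_i)+\frac{p_0-1}2\Big(\sum_{i\notin I}\xi_i^2-(d\cdot\xi)^2\Big),$$
where $\lambda_i=(1+|c_i|)^{1-p_0/2}$ and $\xi_n:=0$. The quadratic form in parentheses is positive definite in the variables $\xi_i$ with $i\notin I$, $i<n$.
\end{lem}

\begin{proof}
Since $\nu^*\cdot T\xi=0$,
$$\eps^2F_k(\xi)=\Big(1+\sum_{i=1}^n\beta_p(\nu_i,-(T\xi)_i)\Big)^{1/p}-1.$$
The function $\beta_p(a,s)$ is comparable to $(|a|+|s|)^{p-2}s^2$, hence $\beta_p(a,2s)\le C\beta_p(a,s)$. This gives the first claim, because $b\mapsto(1+b)^{1/p}-1$ is increasing, concave, and vanishes at $0$.

From \eqref{d} we obtain
\begin{equation}\label{Ti}
\frac{\omega_i}\eps(T\xi)_i\to\xi_i-(d\cdot\xi)d_i.
\end{equation}
The definition of $\omega_i$ gives
\begin{equation}\label{two}
\eps^{-2/p}\frac\eps{\omega_i}\to\lambda_i\quad\mbox{if $i\in I$},\quad\quad\quad\frac{\eps}{\omega_i|\nu_i|}\to0,\quad\frac{|\nu_i|^{p-2}}{\omega_i^2}\to1\quad\mbox{if $i\notin I$}.
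\end{equation}
We use the homogeneity of $\beta_p$ in the first case and Taylor's formula in the second. Locally uniformly in $s$,
$$\eps^{-2}\beta_p\left(\nu_i,\frac{\eps s}{\omega_i}\right)\to\begin{cases}\beta_{p_0}(c_i,\lambda_is)&\mbox{if $i\in I$},\\ \frac12p_0(p_0-1)s^2&\mbox{if $i\notin I$}.\end{cases}$$
The formula for $G$ follows, since $|d|=1$ and $d_i=0$ for $i\in I$. The last claim is a consequence of $(d\cdot\xi)^2\le(1-d_n^2)\sum_{i\notin I}\xi_i^2$.
\end{proof}

The function $G$ is superlinear, so the Legendre transforms $F_k^*$ converge to $G^*$ locally uniformly. By \eqref{HF} and Young's inequality, for $\sigma$ in a bounded set of $\R^{n-1}$,
\begin{equation}\label{Y}
-\sigma\cdot N'\le H_k(N)+F_k^*(\sigma)N_n^++F_k^*(-\sigma)N_n^-.
\end{equation}
This holds also when $N_n=0$, by continuity. Taking $|\sigma|=1$ we find
\begin{equation}\label{Nb}
|N|\le H_k(N)+C|N_n|.
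\end{equation}

\begin{prop}[Compactness]\label{PK}
Along a subsequence, there exists $v\in C^1(D)$ with $v(0)=0$ and $|v|\le1$, such that for each compact set $K\subset D$ and each $\delta>0$,
$$\{t<v(y)-\delta\}\subset\tilde E_k\subset\{t\le v(y)+\delta\}\quad\mbox{in}\quad K\times(-4,4),$$
for all large $k$.
\end{prop}

\begin{proof}
Integrals over $\Gamma_k$ are taken with respect to $\Hh^{n-1}$.

\smallskip

{\it Step 1: Energy bounds.} Let $\psi\in C^\infty(\overline D)$ satisfy $\psi\ge-2$ in $D$, and $\psi>2$ on $\p D$. For $s\in(0,1)$ let
$$A_s:=\tilde E_k\cap\{t>\psi-s\},\quad\quad V_k(s):=|A_s|.$$
For a.e. $s$, the reduced boundary of $A_s$ consists of $\Gamma_{k,s}:=\Gamma_k\cap\{t>\psi-s\}$ and of the graph of $\psi-s$ over a set $D_s$ with $|D_s|=V_k'(s)$. Comparison with $\tilde E_k\setminus A_s$, and the divergence theorem in $A_s$, give
$$\int_{\Gamma_{k,s}}\Phi_k(N)\le\int_{D_s}\Phi_k(-\nabla\psi,1)\,dy,\quad\quad\int_{\Gamma_{k,s}}N_n=|D_s|.$$
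We subtract and divide by $\eps^2$:
\begin{equation}\label{cap}
\int_{\Gamma_{k,s}}\left(H_k(N)+\frac2{\eps^2}N_n^-\right)\le\int_{D_s}F_k(\nabla\psi)\,dy\le C_\psi V_k'(s).
\end{equation}
By \eqref{Nb} and $|N_n|=N_n+2N_n^-$, the Euclidean perimeter of $A_s$ is at most $C_\psi V_k'(s)$. The isoperimetric inequality implies
\begin{equation}\label{iso}
V_k(s)^{\frac{n-1}n}\le C_\psi V_k'(s).
\end{equation}
Choosing $\psi=-2$ on a compact set $K\subset D$, we also obtain
\begin{equation}\label{en}
\int_{\Gamma_k\cap\{y\in K\}}\left(1+H_k(N)+\eps^{-2}N_n^-\right)\le C_K.
\end{equation}

{\it Step 2: The limit is a subgraph.} By \eqref{en}, a subsequence of $\tilde E_k$ converges in $L^1_{loc}$. The measures $\p_t\chi_{\tilde E_k}=-N_n\Hh^{n-1}|_{\Gamma_k}$ are locally bounded and their positive parts tend to $0$. Thus the limit set is $\{t<v(y)\}$ for some measurable $v$ with $|v|\le1$, and
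\begin{equation}\label{wk}
\int_{\Gamma_k}g(y,t)\,|N_n|\to\int_Dg(y,v(y))\,dy
\end{equation}
for all continuous $g$ with compact support in $y$.

Let $\varphi\in C_c^\infty(D)$, $\varphi\ge0$, and let $\sigma(y)$ be a smooth vector field. We multiply \eqref{Y} by $\varphi$, integrate over $\Gamma_k$, and apply the divergence theorem to the left side. In the limit,
$$-\int_Dv\,\dv(\varphi\sigma)\,dy-\int_D\varphi\,G^*(\sigma)\,dy\le\liminf\int_{\Gamma_k}\varphi H_k(N).$$
Since $\sigma$ is arbitrary and $G$ is convex and superlinear, $v\in W^{1,1}_{loc}(D)$ and
\begin{equation}\label{lsc}
\int_D\varphi\,G(\nabla v)\,dy\le\liminf\int_{\Gamma_k}\varphi H_k(N)<\infty.
\end{equation}

{\it Step 3: The equation for $v$.} The first variation of the $\Phi_k$-perimeter along a vertical field $f(y,t)e_n$ vanishes, that is
$$\int_{\Gamma_k}\big(\Phi_k(N)\,\p_tf-N_n\nabla\Phi_k(N)\cdot\nabla f\big)=0.$$
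We take $f=\varphi(y)(t-w(y))$ with $w$ smooth, cut off in $t$ away from $\Gamma_k$. In the decomposition $\Phi_k=|N_n|+\eps^2H_k$, the first term gives no contribution to the integrand. We set $\xi=-N'/N_n$ where $N_n\neq 0$, and $Z=(w-t)\nabla\varphi$. By \eqref{HF} the identity becomes
$$\int_{\Gamma_k}\varphi H_k(N)=\int_{\Gamma_k\cap\{N_n\ne0\}}\Big(\varphi\big[F_k(\xi)+\nabla F_k(\xi)\cdot(\nabla w-\xi)\big]+\nabla F_k(\xi)\cdot Z\Big)|N_n|.$$
The expression in square brackets is at most $F_k(\nabla w)$. For any $\theta>0$, convexity and Lemma \ref{LG} give
$$\nabla F_k(\xi)\cdot Z\le\theta F_k(\xi+Z/\theta)\le C\theta F_k(\xi)+\theta F_k(2Z/\theta).$$
We let $k\to\infty$ and use \eqref{en}, \eqref{wk} and \eqref{lsc}:
\begin{equation}\label{min}
\int_D\varphi\,G(\nabla v)\le\int_D\varphi\,G(\nabla w)+C_\varphi\theta+\theta\int_DG\left(\frac2\theta(w-v)\nabla\varphi\right).
\end{equation}

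Given $h\in C_c^\infty(D)$, we choose $\varphi=1$ near the support of $h$, and we let $w$ run through the mollifications of $v+h$. The last integral in \eqref{min} tends to $0$ by bounded convergence. We estimate the first integral on the right by Jensen's inequality, and then we let $\theta\to0$. The result is
$$\int_D\varphi\,G(\nabla v)\le\int_D\varphi\,G(\nabla v+\nabla h).$$
Therefore $v$ is a bounded weak solution of $\dv\nabla G(\nabla v)=0$ with locally finite energy.

We now subtract from $v$ the function $\sum_{i\in I}c_iy_i/\lambda_i$, dilate the variables $y_i$ with $i\in I$, and make a linear change of the remaining variables. By Lemma \ref{LG} the equation turns into \eqref{ort}, with $p_i=p_0$ for $i\in I$ and $p_i=2$ otherwise. If $p_0=2$ this is the Laplace equation, and if $p_0>2$ we apply Theorem \ref{TL}. In both cases $v\in C^1(D)$.

\smallskip

{\it Step 4: Uniform convergence.} Assume that $(y_k,t_k)\in\p\tilde E_k$ converge to $(y_0,t_0)$, with $y_0\in D$. We use Step 1 with
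$$\psi=t_0+M|y-y_0|^2,\quad\quad M\mbox{ large}.$$
Fix $s\in(0,1)$. For large $k$ the open set $\{t>\psi-s/2\}$ contains $(y_k,t_k)$, hence $V_k(s/2)>0$. Integrating \eqref{iso} from $s/2$ to $s$ we find $V_k(s)\ge c_Ms^n$. It follows that $v>\psi-s$ at some point. We let $M\to\infty$ and $s\to0$, and the continuity of $v$ gives $v(y_0)\ge t_0$.

The same argument, applied to the reflection through the origin of the complement of $\tilde E_k$, gives $v(y_0)\le t_0$. Thus $\p\tilde E_k$ accumulates only on the graph of $v$, which proves the inclusions. Since $0\in\p\tilde E_k$, we have $v(0)=0$.
\end{proof}

\section{Proof of Theorem \ref{TI}}

We argue by contradiction. If the theorem fails, there are $p_k\to p_0$, $\eps_k\to0$ and $E_k\in\mathcal S(1,\eps_k)$ such that
\begin{equation}\label{con}
E_k\notin\mathcal S(\rho,\eps_k/2)\quad\mbox{for all}\quad\rho\in[1/k,1/2].
\end{equation}
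We keep the notation of Section 3, and we let $v$ be given by Proposition \ref{PK}. The constants below may depend on this sequence and on $v$, but not on $k$ or $\rho$. The new normal is
$$\nu':=\frac{\nu-Ta}{|\nu-Ta|_p},\quad\quad a:=\nabla v(0).$$

First we compare the boxes. By Lemma \ref{LG} and \eqref{Ti},
$$1\le|\nu-Ta|_p\le1+C\eps^2,\quad\quad|(Ta)_i|\le C\eps/\omega_i.$$
In view of \eqref{two}, if $i\in I$ then $|\nu_i|$ and $|\nu_i'|$ are both bounded by $C\eps^{2/p}$, and if $i\notin I$ then $\nu_i'/\nu_i\to1$. In either case $\omega_i(\nu',\eps/2)\le C_1\omega_i(\nu,\eps)$. Together with \eqref{yb}, this gives
$$Q_\rho(\nu',\eps/2)\subset Q_{C_1\rho}(\nu,\eps)\subset\{|y|\le C_2\rho\}.$$
We fix $\rho\le 1/2$ so small that $C_1\rho\le1$, the ball $K:=\{|y|\le C_2\rho\}$ is contained in $D$, and
$$|v(y)-a\cdot y|\le\rho/4\quad\mbox{in}\quad K.$$

By \eqref{T},
$$x\cdot\nu'=\frac{\eps\,(t-a\cdot y)}{|\nu-Ta|_p}.$$
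Let $x\in Q_\rho(\nu',\eps/2)$ satisfy $x\cdot\nu'>\eps\rho/2$. Then $t>a\cdot y+\rho/2\ge v(y)+\rho/4$. If $t>1$, then $x\notin E_k$ by hypothesis. If $t\le1$, the same conclusion holds for all large $k$ by Proposition \ref{PK} with $\delta=\rho/4$. In the same way, $x\in E_k$ if $x\cdot\nu'<-\eps\rho/2$. Hence $E_k\in\mathcal S(\rho,\eps_k/2)$ for all large $k$, which contradicts \eqref{con}.
\qed

\

\noindent\textit{Proof of Corollary $\ref{CF}$.}
Let $\gamma:=\min\{1,2/p\}$. For all $\nu$ and $\eps$ we have
$$c\,\eps^{1-\gamma}\le\omega_i(\nu,\eps)\le C\eps^{-1}.$$
Let $x\in\p E\cap B_{1/2}$. By the upper bound, the boxes $Q_{r_0}(\nu,\eps_0)$ lie in $B_{1/2}$ when $r_0$ is a small multiple of $\eps_0$. If $\delta_0$ is a small multiple of $\eps_0r_0$, then $E-x\in\mathcal S(r_0,\eps_0)$. We apply Theorem \ref{TI} repeatedly, after dilations, and obtain radii $r_j$ with
$$E-x\in\mathcal S(r_j,\eps_j),\quad\quad\eps_j=2^{-j}\eps_0,\quad\quad\rho_0\le r_{j+1}/r_j\le1/2.$$
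By the lower bound on $\omega_i$, the set $E$ is $C\eps_j^\gamma$-flat in the ball of center $x$ and radius $R_j=c\,\eps_j^{1-\gamma}r_j$. Since $\rho_0/2\le R_{j+1}/R_j\le1/2$, it is $Cr^\alpha$-flat in $B_r(x)$ for all $r\le1/2$. As is well known, this decay at all boundary points implies that $\p E\cap B_{1/2}$ is of class $C^{1,\alpha}$.
\qed

\section{Proof of Theorems \ref{T1}, \ref{T2} and \ref{TG}}

We begin with the exponents close to $2$. In the next two statements $\delta_0$ is the constant of Corollary \ref{CF} for $p_0=2$. It is essential that it does not depend on $p$.

\begin{lem}\label{L2}
Let $E$ be a global minimizer of $P_p$ with $0\in\p E$. Assume that $n\le7$, or that $n=8$ and $E-se_n\subset E$ for all $s>0$. If $|p-2|$ is sufficiently small, then $E$ is a half-space.
\end{lem}

\begin{proof}
For $p=2$ this is classical \cite{G}, and we recall the argument for $n=8$. A tangent cone at infinity is monotone in the direction $e_n$, and it has a smooth connected link with second fundamental form $A$. On the link, the last component $f\ge0$ of the normal solves $\Delta f+|A|^2f=0$. Thus either $A\equiv0$ or $f\equiv0$. In the second case the cone is invariant along $e_n$, hence smooth at the origin. In both cases the cone is a half-space, and so is $E$.

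The hypotheses are preserved under limits. By compactness, if $|p-2|$ is small then every such $E$ is $\delta_0$-flat in $B_1$. They are also invariant under dilations, so $E$ is $\delta_0$-flat in every $B_R$. By Corollary \ref{CF} it is $C(r/R)^\alpha$-flat in $B_r$, and we let $R\to\infty$.
\end{proof}

\begin{prop}\label{P8}
Let $n\ge8$ and $\ell>n-8$. If $|p-2|$ is sufficiently small, depending on $n$ and $\ell$, then $\Hh^\ell(\Sigma)=0$ for all minimizers of $P_p$.
\end{prop}

\begin{proof}
We claim that for each minimizer in $B_1$, the set $\Sigma\cap\overline B_{1/2}$ can be covered by finitely many balls $B_{r_i}(x_i)$ with
$$x_i\in\overline B_{1/2},\quad\quad r_i\le1/4,\quad\quad\sum(2r_i)^\ell\le1/2.$$
Otherwise there are counterexamples $E_k$, with $p_k\to2$, which converge to a minimizer $E$ of the Euclidean perimeter. The singular set of $E$ has dimension at most $n-8$ \cite{G}, so it admits such a cover. By Corollary \ref{CF}, singular points of $E_k$ can accumulate only at singular points of $E$. The same cover then works for $E_k$ with $k$ large, and the claim is proved.

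We apply the claim again in each ball $B_{2r_i}(x_i)$, and so on. After $j$ steps the sum of the $\ell$-th powers of the diameters is at most $2^{-j}$.
\end{proof}

Next we fix $p\ge2$. The Hessian of $|\cdot|_p$ is then bounded on the unit sphere, and this makes the union of a minimizer and a translate almost minimizing.

\begin{lem}\label{LT}
Let $p\ge2$, let $E$ be a minimizer in $\Omega$, and let $\varphi\in C_c^\infty(\Omega)$ and $z\in\R^n$ satisfy $|z|\,\|\nabla\varphi\|_{L^\infty}\le1/4$. If $U\Subset\Omega$ and $\varphi=1$ in $U-z$, then
$$\Def\big(E\cup(E+z),U\big)\le C|z|^2\int_{\p^*E}|\nabla\varphi|^2\,d\Hh^{n-1}.$$
\end{lem}

\begin{proof}
We denote the right side by $\kappa$, and we compute all perimeters in an open set $\Omega'\Subset\Omega$ which contains $\overline U$ and the support of $\varphi$. Let $E_\pm$ be the images of $E$ under the diffeomorphisms $x\mapsto x\pm\varphi(x)z$. Then
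$$P_p(E_\pm)=\int_{\p^*E\cap\Omega'}|\nu_E\pm W|_p\,d\Hh^{n-1},\quad\quad W:=(z\cdot\nabla\varphi)\nu_E-(z\cdot\nu_E)\nabla\varphi.$$
Since $|W|\le2|z||\nabla\varphi|\le1/2$, the bound on the Hessian gives
$$P_p(E_+)+P_p(E_-)\le2P_p(E)+\kappa.$$
Moreover
$$P_p(E\cup E_+)+P_p(E\cap E_+)\le P_p(E)+P_p(E_+).$$
The sets $E_-$ and $E\cap E_+$ are competitors for $E$, hence $P_p(E\cup E_+)\le P_p(E)+\kappa$. Every modification of $E\cup E_+$ in $U$ is a competitor as well, so $\Def(E\cup E_+,U)\le\kappa$. Finally, $E_+=E+z$ in $U$.
\end{proof}

\begin{lem}\label{LW}
Let $E$ be a global minimizer with nonempty boundary. If $E\cup(E+z)$ is a global minimizer for every $z\in\R^n$, then $E$ is a half-space.
\end{lem}

\begin{proof}
Let $x,x'\in\p^*E$ have normals $e,e'$. The blow-up of $E\cup(E+x-x')$ at $x$ is a minimizer, and it is the union of two half-spaces with normals $e$ and $e'$. If $e\ne\pm e'$, its complement is a convex wedge. Since $|e+e'|_p<|e|_p+|e'|_p$, we decrease the energy by cutting off a long portion of the edge with a hyperplane orthogonal to $e+e'$. This is impossible.

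Therefore $\nu_E=\pm e$ on $\p^*E$, and $\chi_E$ depends only on $x\cdot e$. If $\p E$ contained two hyperplanes, we could decrease the energy by removing or filling the slab between two consecutive ones inside a wide cylinder.
\end{proof}

\begin{prop}\label{P3}
Let $p\ge2$ and let $E$ be a minimizer of $P_p$. Then $\Sigma=\emptyset$ if $n\le3$, and $\Hh^{n-3}(\Sigma)=0$ if $n>3$.
\end{prop}

\begin{proof}
{\it Claim:} There exist $R,c>0$ and a finite set $\mathcal Z\subset B_R$ such that, if $E$ is a minimizer in $B_{2R}$ and $0\in\Sigma$, then
$$\sum_{z\in\mathcal Z}\Def\big(E\cup(E+z),B_R\big)\ge c.$$

If not, we take counterexamples $E_k$ with $R_k\to\infty$, $c_k\to0$, and $\mathcal Z_k$ increasing to a dense set. A subsequence converges to a global minimizer $E$ with $0\in\p E$. By compactness $E\cup(E+z)$ is a global minimizer for a dense set of $z$, and then for all $z$. By Lemma \ref{LW}, $E$ is a half-space. Corollary \ref{CF} shows that $0$ is a regular point of $E_k$ for large $k$, a contradiction.

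\smallskip

Now let $E$ be a minimizer in $B_1$, and let $\Sigma':=\Sigma\cap\overline B_{1/4}$. Denote by $M(\tau)$ the largest number of disjoint balls of radius $R\tau$ centered on $\Sigma'$. The concentric balls of radius $2R\tau$ cover $\Sigma'$. Let $\varphi\in C_c^\infty(B_{1/2})$ be equal to $1$ near $\Sigma'$. For small $\tau$ we apply the rescaled Claim in each of the disjoint balls, and Lemma \ref{LT} in their union with the vectors $\tau z$, $z\in\mathcal Z$. We obtain
\begin{equation}\label{cnt}
M(\tau)\,\tau^{n-1}\le C\tau^2\int_{\p^*E}|\nabla\varphi|^2\,d\Hh^{n-1},
\end{equation}
with $C$ independent of $\varphi$.

One fixed choice of $\varphi$ gives $M(\tau)\le C\tau^{3-n}$. By the area bound, for all small $r$,
$$\Hh^{n-1}\big(\p^*E\cap\{\dist(\cdot,\Sigma')<r\}\big)\le Cr^2.$$
We then choose $\varphi$ equal to $1$ where $\dist(\cdot,\Sigma')\le r^2$ and to $0$ where $\dist(\cdot,\Sigma')\ge r$, with
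$$|\nabla\varphi|\le\frac C{|\log r|\,\dist(\cdot,\Sigma')}.$$
A sum over dyadic layers bounds the integral in \eqref{cnt} by $C/|\log r|$. Since $r$ is arbitrary, $M(\tau)\tau^{n-3}\to0$ as $\tau\to0$. This proves both statements for $\Sigma'$, and the general case follows by translations and dilations.
\end{proof}

\noindent\textit{Proof of Theorem $\ref{TG}$.}
For $p$ close to $2$, part a) is contained in Lemma \ref{L2}. If $n\le3$ and $p\ge2$, we use Lemma \ref{LT} with a logarithmic cutoff between $B_R$ and $B_{R^2}$. By the area bound, $\int_{\p^*E}|\nabla\varphi|^2\le C/\log R$. We let $R\to\infty$ and find that $E\cup(E+z)$ is a global minimizer for all $z$. Then Lemma \ref{LW} applies.

For part b), let $n=m+1$, $U(x):=x_n-u(x_1,\dots,x_m)$, and let $X$ be the gradient of $|\cdot|_p$ evaluated at $\nabla U$. Then
$$|X|_q=1,\quad\quad X\cdot\nabla U=|\nabla U|_p,\quad\quad\dv X=0.$$
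Thus $U$ minimizes $\int|\nabla U|_p$ under compactly supported $BV$ perturbations. By the coarea formula, as in \cite{BDG}, its sublevel sets are global minimizers of $P_p$. They are the vertical translates of the subgraph of $u$, and Lemma \ref{L2} shows that they are half-spaces.
\qed

\

\noindent\textit{Proof of Theorem $\ref{T1}$.}
Corollary \ref{CF} is available for every $p>2-\eta$. It shows that $\p E\setminus\Sigma$ is of class $C^{1,\alpha}$, and that a point is regular if one of its blow-ups is a half-space. Blow-ups are global minimizers, so $\Sigma=\emptyset$ if $n\le7$ and $|p-2|<\eta$, by Theorem \ref{TG}. The remaining assertions follow from Proposition \ref{P3} if $p\ge2$, and from Proposition \ref{P8} with $\ell=n-3$ if $p<2$ and $n\ge8$.
\qed

\

It remains to verify the examples.

\

\noindent\textit{Proof of Proposition $\ref{PC}$.}
Let $r=|y|_q$, $s=|z|_q$ and $E=\{r<s\}$. We set
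$$b:=m-\frac32,\quad\quad c:=(p-1)b,$$
so that $cq=b+c$. Condition \eqref{thr} says that $bc\ge2(m-1)$, and in particular $c>2$. Consider the vector field
$$X:=\frac{(r^{c-1}y,\,-s^{c-1}z)}{J^{1/q}},\quad\quad J:=r^{b+c}+s^{b+c}.$$
It is homogeneous of degree $0$, it is $C^1$ away from the origin, and $|X|_q=1$. On $\p E\setminus\{0\}$ the outer normal is a positive multiple of $(\nabla r,-\nabla s)$. Since $|\nabla r|_p=|\nabla s|_p=1$, $y\cdot\nabla r=r$ and $z\cdot\nabla s=s$, we have there
$$X\cdot(\nabla r,-\nabla s)=2^{1/p}=|(\nabla r,-\nabla s)|_p.$$
Hence $X\cdot\nu_E=|\nu_E|_p$. A direct computation gives
$$J^{1+1/q}\dv X=(m-1)\left(r^{b+2c-1}-s^{b+2c-1}\right)-(m-1+c)(rs)^{c-1}\left(r^{b+1}-s^{b+1}\right).$$
If $r/s=e^{2\theta}$, the right side is a positive multiple of
\begin{equation}\label{sh}
(m-1)\sinh\big((b+2c-1)\theta\big)-(m-1+c)\sinh\big((b+1)\theta\big).
\end{equation}
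We have $b+2c-1>b+1$, and
$$(m-1)(b+2c-1)-(m-1+c)(b+1)=bc-2(m-1)\ge0.$$
For $\theta>0$ the function $\lambda\mapsto\sinh(\lambda\theta)/\lambda$ is increasing, so \eqref{sh} is nonnegative. As it is odd in $\theta$, we conclude that $\dv X\le0$ in $E$ and $\dv X\ge0$ outside $E$.

If $E\triangle E'\Subset B_R$, the divergence theorem gives
$$P_p(E',B_R)\ge\int_{\p^*E'\cap B_R}X\cdot\nu_{E'}=P_p(E,B_R)+\int_{B_R}(\chi_{E'}-\chi_E)\dv X\ge P_p(E,B_R).$$
The origin does not contribute, since $X$ is bounded.
\qed

\

\noindent\textit{Proof of Theorem $\ref{T2}$.}
Theorem \ref{T1} gives $k(p)\ge8$ for $p$ close to $2$, and $k(p)\ge4$ for $p\ge2$. The cones of Proposition \ref{PC} are singular at the origin. With $m=4$ they give $k(p)\le8$ for $p\ge49/25$, and with $m=2$ they give $k(p)\le4$ for $p\ge9$.
\qed

\end{document}
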